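# Meanders with exactly 2N crossings and a fixed number of minimal arcs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Delecroix, Goujard, Zograf and Zorich found the asymptotic number of meanders with $p$ minimal arcs and *at most* $2N$ crossings. We find the asymptotic number with *exactly* $2N$ crossings, for every $p$, with a power-saving error term. The answer contains an explicit arithmetic factor, invisible in the cumulative count, which depends on the parity and the prime divisors of $N$. The proof combines the circle method with a uniform spectral gap for congruence covers of a stratum of quadratic differentials.

## 1. Introduction

### 1.1. Known results

A *meander* is a simple closed curve in the plane transverse to the horizontal line, up to isotopy preserving the line. An arc is *minimal* if it joins adjacent crossings, and *maximal* if it joins the first crossing to the last. For $N\ge2$, let $m_p^+(N)$ and $m_p^-(N)$ count meanders with exactly $2N$ crossings and $p$ minimal arcs, with and without a maximal arc respectively. For $n\ge4$ put

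$$B_n=\binom{2n-4}{n-2},\qquad K_n=\frac{B_n^2}{n!\,(n-4)!}\Big(\frac2{\pi^2}\Big)^{n-3}.$$

The main theorem of Delecroix, Goujard, Zograf and Zorich [DGZZ1, Theorem 1.1] is

$$\sum_{N\le N_0}m_p^+(N)\sim (p+1)K_{p+1}\frac{N_0^{2p-4}}{2p-4},\qquad \sum_{N\le N_0}m_p^-(N)\sim 2K_p\frac{N_0^{2p-5}}{2p-5}.\tag{1}$$

They later extended the cumulative count to higher genus [DGZZ2]. Building on Eskin–Mirzakhani–Mohammadi [EMM], Arana-Herrera [AH] proved a power saving for the underlying cumulative count of square-tiled surfaces in any stratum. This gives a relative error $O(N_0^{-\kappa})$ in (1), for some small $\kappa>0$.

These error terms are larger than a single summand. To my knowledge, no asymptotic formula for $m_p^\pm(N)$ was known, apart from the elementary cases $m_3^+$ and $m_4^-$. For the related class of lieanders, Delecroix [De] observed numerically an unexplained dependence on the factorization of $N$.

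### 1.2. New results

For $n\ge4$, put $d=2n-6$ and define

$$\Pi_n(N)=(1-2^{-d})\,\zeta(d)\prod_{\ell\mid N,\ \ell\text{ odd prime}}(1-\ell^{1-d}),$$

$$\beta_{n,k}=\frac{\binom{n-2}{k-1}}{\binom{2n-4}{2k-2}},\qquad \beta_n=\frac1{B_n}\sum_{k=2}^{n-2}\binom nk\binom{n-4}{k-2}\beta_{n,k},$$

$$\mathfrak S_n(N)=\big(1-(-1)^N\beta_n\big)\,\Pi_n(N).$$

The number $\beta_n$ is a weighted average of the $\beta_{n,k}$, so $0<\beta_n<1$. The first values are $\beta_4=1/3$, $\beta_5=1/5$ and $\beta_6=27/245$.

**Theorem 1.** *For every fixed $p$ there is $\kappa>0$ such that*

$$m_p^+(N)=(p+1)K_{p+1}\,\mathfrak S_{p+1}(N)\,N^{2p-5}\,\big(1+O(N^{-\kappa})\big)\qquad(p\ge3),$$

$$m_p^-(N)=2K_p\,\mathfrak S_p(N)\,N^{2p-6}\,\big(1+O(N^{-\kappa})\big)\qquad(p\ge4).$$

Expanding the product over divisors gives $\sum_{N\le N_0}\mathfrak S_n(N)=N_0+O(\log N_0)$. So Theorem 1 implies (1) with a power saving. Since $\mathfrak S_n(N)$ has no limit, the formal derivative of (1) is false for every $p$. For example,

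$$m_4^+(N)\sim N^3\prod_{\ell\mid N,\ \ell\text{ odd prime}}(1-\ell^{-3})\times\begin{cases}5/6,&N\text{ odd},\\ 5/9,&N\text{ even}.\end{cases}$$

We also refine [DGZZ1, Theorem 1.2]. Fix two trivalent plane trees with $k$ and $n-k$ leaves, where $2\le k\le n-2$. On each tree choose positive integer edge weights with sum $N$, uniformly at random. This gives two systems of $N$ arcs in a disc, dual to the trees. Glue the discs in one of the $2N$ possible ways, uniformly at random.

**Theorem 2.** *For some $\kappa=\kappa(n)>0$, the probability of obtaining a single closed curve is*

$$\frac{B_n}2\Big(\frac2{\pi^2}\Big)^{n-3}\big(1-(-1)^N\beta_{n,k}\big)\,\Pi_n(N)+O(N^{-\kappa}).$$

After averaging over $N$, the answer does not depend on $k$, as found in [DGZZ1]. At a given $N$ it does. For $n=6$ and $N\to\infty$ through primes, the limit is $1/3$ for $k=2$ and $19/60$ for $k=3$.

For $n=5$ the exact probability is $(L_N^{3,1}+L_N^{3,2})/\big(N\binom{N-1}2\big)$, in terms of the numbers tabulated in [De]. This gives an independent check.

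| $N$ | 46 | 47 | 48 | 49 | 50 |
|---|---|---|---|---|---|
| exact | .328 | .473 | .318 | .479 | .330 |
| main term of Theorem 2 | .333 | .500 | .321 | .499 | .331 |

The averaged value is $40/\pi^4\approx.411$.

The exponent $\kappa$ is not explicit and the estimates are not uniform in $p$. They therefore say nothing about the total number of meanders.

### 1.3. Method

As in [DGZZ1], meanders are integer points $(x,y)$ in period coordinates, and locally they form a product set $A'\times A$. The number of crossings is $2\langle x,y\rangle$, for a unimodular bilinear form.

The main observation is that the circle method can count solutions of $\langle x,y\rangle=N$ in a product set once each factor is equidistributed in boxes and residue classes (§6). We prove this equidistribution in §5 by making the horocycle argument of [DGZZ1] quantitative. That requires a spectral gap uniform in the modulus, which we prove in §3.

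Throughout, $C$ and $\kappa$ denote large and small positive constants that may change from line to line. They and all implied constants depend only on $n$, unless stated otherwise. We write $e(t)=e^{2\pi it}$.

## 2. Reduction to square-tiled surfaces

### 2.1. The stratum

Fix $n\ge5$, so that $d=2n-6\ge4$. Let $\mathcal Q$ be the moduli space of quadratic differentials on the sphere with $n$ simple poles and $n-4$ simple zeros, all labelled. It is a connected complex manifold of dimension $d$. Let $\Sigma$ be the set of labels.

We identify a point of $\mathcal Q$ with its canonical double cover $S=(S,\omega)$. This is a hyperelliptic translation surface of genus $d/2$. Its involution $\iota$ satisfies $\iota^*\omega=-\omega$, and its Weierstrass points are labelled by $\Sigma$. Saddle connections join points of $\Sigma$, and $\operatorname{sys}S$ is the length of a shortest one.

No nontrivial automorphism preserves both $\omega$ and the labels. Hence the groups $H^1(S;\mathbb Z)\cong\mathbb Z^d$ form a local system, with its symplectic form $\langle\, ,\rangle$. The classes $x=[\operatorname{Re}\omega]$ and $y=[\operatorname{Im}\omega]$ are local coordinates, and $\operatorname{area}S=\langle x,y\rangle$. The group $G=\mathrm{SL}_2(\mathbb R)$ acts, and we write

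$$g_t(x,y)=(e^tx,e^{-t}y),\qquad u_s(x,y)=(x+sy,y).$$

Let $\mathrm{vol}=dx\,dy$. On the hypersurface $\mathcal Q_1$ of area one, define $\lambda(F)=d\cdot\mathrm{vol}((0,1]\cdot F)$. Then $d\mathrm{vol}=r^{d-1}dr\,d\lambda$, where $r$ is the area. We also write $\lambda$ for the analogous measure on the quadric $\langle x,y\rangle=1$ in $\mathbb R^{2d}$.

We use three known facts.

**(F1)** [DGZZ1, §2.1 and Appendix A]. The points of $\mathcal Q$ with $x,y$ integral and area $N$ are those for which $S/\iota$ is tiled by $2N$ squares of side $1/2$. By duality they correspond to connected ordered pairs of transverse multicurves on the sphere with $2N$ crossings, whose faces are $n$ labelled bigons, $n-4$ labelled hexagons, and quadrilaterals. The components of the two multicurves correspond to the horizontal and vertical bands of squares.

**(F2)** [AEZ]. The total mass is $\Lambda:=\lambda(\mathcal Q_1)=2(\pi^2/2)^{n-3}$. This is half of $\operatorname{Vol}_1$ in [DGZZ1]. Put $\mu=\lambda/\Lambda$.

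**(F3)** [AC], [Mu, Chapter IIIa]. The monodromy group of $H^1(S;\mathbb Z)$ is

$$\Gamma=\ker\big(\mathrm{Sp}_d(\mathbb Z)\to\mathrm{Sp}_d(\mathbb Z/2)\big).$$

Indeed, the labels trivialize cohomology modulo 2, and by A'Campo's theorem the pure braids of the branch points map onto $\Gamma$. A subset $E\subset\Sigma$ of even size defines a class $\epsilon_E\in H^1(S;\mathbb Z/2)$. Its value on the cycle covering an arc from $i$ to $j$ is $|E\cap\{i,j\}|$. Moreover $\langle\epsilon_E,\epsilon_{E'}\rangle\equiv|E\cap E'|\pmod 2$.

For a nonzero class $\epsilon$ modulo 2, let $\Omega_{\epsilon,q}$ be the set of primitive vectors in $(\mathbb Z/q)^d$, required to reduce to $\epsilon$ if $q$ is even. Let $\sigma_{\epsilon,q}$ be the uniform probability on this set. Note that $|\Omega_{\epsilon,q}|\gg q^d$.

**Lemma 2.1.** *The group $\Gamma$ is transitive on $\Omega_{\epsilon,q}$.*

*Proof.* The reduction of $\mathrm{Sp}_d(\mathbb Z)$ to any modulus is surjective, so we may work one prime power at a time. A primitive vector extends to a symplectic basis, which settles odd prime powers.

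Modulo $2^j$, let $v,v'$ both reduce to $\epsilon$. Extend $\epsilon$ to a symplectic basis modulo 2. By symplectic Gram–Schmidt, lift it to symplectic bases beginning with $v$ and with $v'$. The change of basis is the identity modulo 2. ∎

### 2.2. Surfaces with one band

If $S/\iota$ has a single horizontal band, its horizontal saddle connections form an unordered pair of trivalent plane trees with vertices labelled by $\Sigma$. Call this pair the *horizontal diagram* $\mathcal D$. The *vertical diagram* is defined by rotating the surface through $\pi/2$.

Call $E\subset\Sigma$ *admissible* if it consists of $k$ poles and $k-2$ zeros for some $k$. The vertex sets of the two trees are complementary admissible sets $E,E^c$.

Let $\mathcal L_{\mathcal D}$ be the set of integer points with a single horizontal band and diagram $\mathcal D$. Let $\mathcal L_{\mathcal D}(N)$ consist of those of area $N$. The trees have $2k-3$ and $2n-2k-3$ edges. A surface is specified uniquely by positive integer weights of sum $N$ on each tree and one of $2N$ twists. Therefore

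$$|\mathcal L_{\mathcal D}(N)|=c_{\mathcal D}N^{d-1}+O(N^{d-2}),\qquad c_{\mathcal D}=\frac2{(2k-4)!\,(2n-2k-4)!}.\tag{2}$$

The shear $u_1$ permutes $\mathcal L_{\mathcal D}(N)$. Put $\delta_{\mathcal D}=c_{\mathcal D}/\Lambda$.

**Lemma 2.2.** *For $S\in\mathcal L_{\mathcal D}$, the class $y$ is primitive and reduces to $\epsilon_E$ modulo 2.*

*Proof.* The core curve of the band encloses the even set $E$, so it has two lifts $\alpha',\alpha''$. Orient them by $\omega$. Then $\alpha''=-\iota\alpha'$ is homologous to $\alpha'$, because $\iota_*=-1$.

Both cylinders have height $1/2$, so $y$ is Poincaré dual to $\pm\alpha'$. This simple closed curve has nonzero period, so its class is primitive. The cycle covering an arc from $i$ to $j$ meets $\alpha'$ an odd number of times exactly when the core curve separates $i$ from $j$. ∎

Sections 3–7 prove the following statement.

**Theorem 3.** *Let $n\ge5$, and let $\mathcal D,\mathcal D'$ be diagrams with admissible sets $E,E'$. The number of $S\in\mathcal L_{\mathcal D}(N)$ having a single vertical band and vertical diagram $\mathcal D'$ is*

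$$\frac{c_{\mathcal D}c_{\mathcal D'}}{\Lambda}\big(1+(-1)^{N+|E\cap E'|}\big)\,\Pi_n(N)\,N^{d-1}+O(N^{d-1-\kappa}).$$

### 2.3. Deduction of Theorems 1 and 2

First let $n\ge5$. There are $(V-2)!/\prod(d_i-1)!$ trees on $V$ labelled vertices with prescribed degrees $d_i$, and each has $\prod(d_i-1)!$ plane structures. So an admissible set with $k$ poles carries $(2k-4)!$ plane trees. By (2), the constants $c_{\mathcal D}$ belonging to a partition $\{E,E^c\}$ sum to 2. A sum over diagrams weighted by $c_{\mathcal D}$ is therefore an unweighted sum over admissible sets.

The number of admissible sets is $\sum_k\binom nk\binom{n-4}{k-2}=B_n$. Let $E$ have $k$ poles, and put $a=k-1$, $b=n-k-1$. Marking poles by $t$ and zeros by $t^{-1}$ gives

$$\begin{aligned}\sum_{E'\text{ admissible}}(-1)^{|E\cap E'|}&=[t^2]\,(1-t)^k(1+t)^{n-k}(1-t^{-1})^{k-2}(1+t^{-1})^{n-k-2}\\&=(-1)^k\,[t^{a+b}]\,(1-t)^{2a}(1+t)^{2b}\\&=-\frac{4^{a+b}}{\pi}\int_0^\pi\sin^{2a}\theta\,\cos^{2b}\theta\,d\theta\\&=-\frac{(2a)!\,(2b)!}{a!\,b!\,(a+b)!}=-B_n\beta_{n,k}.\end{aligned}$$

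Summing Theorem 3 over $\mathcal D'$ and dividing by (2) proves Theorem 2.

Let $P_n(N)$ count ordered pairs of transverse simple closed curves on the oriented sphere with $2N$ crossings and $n$ bigons, with weights $1/|\mathrm{Aut}|$. If some face has more than six sides, the two reduced dual trees have at most $d-1$ edges in total. As in (2), there are $O(N^{d-2})$ such pairs. For the other pairs, sum Theorem 3 over $\mathcal D,\mathcal D'$ and divide by the number $n!\,(n-4)!$ of labellings. We get

$$P_n(N)=\tfrac12K_n\,\mathfrak S_n(N)\,N^{2n-7}+O(N^{2n-7-\kappa}).\tag{3}$$

A plane meander is such a pair together with one of the $4N$ oriented edges of the first curve, namely the edge through infinity. Automorphisms act freely on these choices. There is a maximal arc exactly when this edge borders a bigon, and the other bigons correspond to the minimal arcs. For $N\ge2$, no edge borders two bigons. Hence

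$$m_p^+(N)=2(p+1)P_{p+1}(N),\qquad m_p^-(N)=(4N-2p)P_p(N).\tag{4}$$

Since $\mathfrak S_n(N)\asymp1$, this proves Theorem 1 when there are at least five bigons.

For $n=4$, both arc systems consist of $N$ parallel chords. They define two reflections of $\mathbb Z/2N$, whose product is a rotation by $2j$ with $j\in\mathbb Z/N$. The curve is connected exactly when $\gcd(j,N)=1$. So the probability in Theorem 2 is $\varphi(N)/N$. Also $m_3^+(N)=2\varphi(N)$, and (4) gives $P_4(N)=\varphi(N)/4$. These values agree with both theorems, because $\mathfrak S_4(N)=\zeta(2)\varphi(N)/N$. ∎

## 3. A uniform spectral gap

Let $M\to\mathcal Q_1$ be the connected Galois cover with group $\Gamma$ given by the monodromy. The group $G$ acts on $M$, commuting with $\Gamma$. For a unitary representation $(\rho,\mathcal H)$ of $\Gamma$, let $\pi_\rho$ be the representation of $G$ on the $\rho$-equivariant maps $\xi:M\to\mathcal H$ with $\int_{\mathcal Q_1}\|\xi\|^2d\mu<\infty$.

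For strata of Abelian differentials, Magee [Ma] proved a uniform gap on congruence covers using transfer operators. We need the analogue for $\mathcal Q$, and prove it with the defect measures of Gérard and Tartar [Ge, Ta]. The idea of obtaining a gap from the dynamics on frequencies appears in Burger [Bu] and DeWitt–Dolgopyat [DD].

We use the following results.

**(S1)** [AG]. The representation of $G$ on $L^2_0(\mathcal Q_1,\mu)$ has no almost invariant vectors.

**(S2)** [Fo, §2]. Along $g_t$, the Hodge norm of a cohomology class changes by a factor of at most $e^{|t|}$. The Lyapunov exponents of $\mu$ on the symplectic complement of $\operatorname{span}(x,y)$ lie in $(-1,1)$.

Thus, in the Hodge metric, the tangent bundle of $\mathcal Q_1$ has a continuous $g_t$-invariant splitting into

$$V^u=\{(a,0):\langle a,y\rangle=0\},\quad V^0=\mathbb R\,(x,-y),\quad V^s=\{(0,b):\langle x,b\rangle=0\}.$$

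The flow is isometric on $V^0$. For $t\ge0$ it never expands $V^s$, and at almost every point it contracts $V^s$ and expands $V^u$ exponentially. For $t\le 0$ the roles are exchanged.

**(S3)** [BHV, Chapter 1]. Since $d\ge4$, the group $\Gamma$ has Kazhdan's property (T).

**(S4)** [Ra], [CHH]. If a unitary representation $\pi$ of $G$ has no almost invariant vectors, there are $C,\kappa>0$, depending on $\pi$, such that

$$|(\pi(u_s)f,f)|\le C(1+|s|)^{-\kappa}\big(\|f\|+\|\partial_\theta f\|\big)^2\tag{5}$$

for all $f$ in the domain of the generator $\partial_\theta$ of rotations.

**Lemma 3.1.** *Let $\nu$ be a $G$-invariant measure on the cosphere bundle $S^*\mathcal Q_1$ whose projection is at most $\mu$. Then $\nu=0$.*

*Proof.* A covector has three components, its restrictions to $V^u,V^0,V^s$. Suppose two of them are nonzero. Over almost every base point, (S2) shows that the ratio of their norms tends to $0$ or $\infty$ along the flow. The ray of such a covector is not recurrent.

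By Poincaré recurrence, $\nu$ is supported on rays with only one nonzero component. These form four disjoint closed sets: one for $V^u$, one for $V^s$, and two for $V^0$, distinguished by sign.

The support of $\nu$ is rotation invariant and $\mathrm{SO}(2)$ is connected. So each rotation orbit in the support stays in one of the four sets. But the rotation $(x,y)\mapsto(-y,x)$ exchanges the first two sets and also exchanges the last two. The support is therefore empty. ∎

**Lemma 3.2.** *For any unitary representation $(\rho,\mathcal H)$ of $\Gamma$, a strongly measurable, $G$-invariant, $\rho$-equivariant map $\xi:M\to\mathcal H$ is almost everywhere constant.*

*Proof.* This is Hopf's argument. Modify $\xi$ on a null set so that invariance and equivariance hold everywhere. Extend it to surfaces of all areas by scale invariance. It is then invariant under all positive diagonal matrices.

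Take a small period chart $I\times J$ that is a product of cubes. Choose $x\in I$ and $y_0,y_1\in J$ independently and uniformly. For $0\le s\le1$ put

$$y_s=(1-s)y_0+sy_1,\qquad S_s=\operatorname{diag}\big(1,\langle x,y_s\rangle^{-1}\big)\cdot(x,y_s)\in M.$$

The path $s\mapsto S_s$ is tangent to $V^s$, and each $S_s$ has an absolutely continuous law. By (S2) and dominated convergence, the expected length of its image under $g_t$ tends to zero as $t\to+\infty$.

In $\mathcal Q_1$, the laws of $g_tS_0$ and $g_tS_1$ are bounded by a multiple of $\mu$ independent of $t$. By Lusin's theorem and equivariance, $\xi$ is uniformly continuous over compact subsets of $\mathcal Q_1$ of measure arbitrarily close to 1. Hence $\xi(g_tS_0)-\xi(g_tS_1)\to0$ in probability. This difference equals $\xi(x,y_0)-\xi(x,y_1)$, which therefore vanishes almost surely.

Exchanging $x$ and $y$ and reversing time shows that $\xi$ is also independent of $x$. So $\xi$ is almost everywhere locally constant, and $M$ is connected. ∎

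**Proposition 3.3.** *If $\rho$ has no nonzero invariant vector, then $\pi_\rho$ has no almost invariant vectors.*

*Proof.* Suppose $\xi_j$ is an almost invariant sequence of unit vectors. The nonnegative functions $\|\xi_j(\cdot)\|$ are almost invariant in $L^2(\mathcal Q_1)$, so they converge to 1 by (S1).

Fix a nonprincipal ultrafilter. Let $\mathcal H'$ and $\mathbf H$ be the Hilbert ultrapowers of $\mathcal H$ and $L^2(M)\otimes\mathcal H$. The map $f\otimes(h_j)\mapsto(f\otimes h_j)$ embeds $\mathbf H_0=L^2(M)\otimes\mathcal H'$ isometrically in $\mathbf H$.

Bounded operators on $L^2(M)$, and the operators $\rho(\gamma)$, act on $\mathbf H$. They and their adjoints preserve $\mathbf H_0$, so they commute with the orthogonal projection $P$ onto $\mathbf H_0^\perp$. A rank-one operator on $L^2(M)$ maps $\mathbf H$ into $\mathbf H_0$. By norm approximation so does every compact operator. Compact operators therefore vanish on $\mathbf H_0^\perp$.

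For a relatively compact open set $\mathcal O\subset M$, put $\xi_{\mathcal O}=(1_{\mathcal O}\xi_j)_j\in\mathbf H$. Its squared norm is $\mu(\mathcal O)$. Translation by $g\in G$ sends it to $\xi_{g\mathcal O}$. Translation by $\gamma\in\Gamma$, followed by $\rho(\gamma)$, sends it to $\xi_{\gamma\mathcal O}$.

Consider classical pseudodifferential operators of order zero on $M$ with compactly supported kernels [Hö, §18.1]. They are bounded on $L^2(M)$. The principal symbol is a $*$-homomorphism onto $C_c^\infty(S^*M)$. It is equivariant under diffeomorphisms, and its kernel consists of compact operators. For such an operator $A$, set

$$L(A)=(AP\xi_{\mathcal O},P\xi_{\mathcal O}),$$

where $\mathcal O\times\mathcal O$ contains the support of the kernel of $A$. This is independent of $\mathcal O$ and depends only on the symbol. It is invariant under $G\times\Gamma$, and it is nonnegative on symbols of the form $|a|^2$.

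If $a\ge0$ is a symbol, take a real $\phi\in C_c^\infty(M)$ equal to 1 on the projection of its support. Then $a+\varepsilon\phi^2=|\phi\sqrt{a+\varepsilon}|^2$ for every $\varepsilon>0$, so $L(a)\ge0$. Thus $L$ is a $G\times\Gamma$-invariant Radon measure on $S^*M$. Its projection is at most $\mu$, because

$$L(|\phi|^2)=\|P\phi\,\xi_{\mathcal O}\|^2\le\int|\phi|^2d\mu\qquad\text{for all }\phi\in C_c^\infty(M).$$

The measure descends to $S^*\mathcal Q_1$, and Lemma 3.1 shows that it is zero.

It follows that every $\xi_{\mathcal O}$ lies in $\mathbf H_0$. These vectors are compatible under restriction. They glue to a nonzero, $G$-invariant, equivariant map $M\to\mathcal H'$. By Lemma 3.2 this map is constant, and its value is a nonzero $\Gamma$-invariant vector of $\mathcal H'$. So $\rho$ has almost invariant vectors, contradicting (S3). ∎

Let $Y_{\epsilon,q}\to\mathcal Q$ be the finite cover consisting of pairs $(S,v)$ with $v\in\Omega_{\epsilon,q}\subset H^1(S;\mathbb Z/q)$. Give its area-one locus $Y^1_{\epsilon,q}$ the probability measure lifting $\mu$.

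**Corollary 3.4.** *Estimate (5) holds on $L^2_0(Y^1_{\epsilon,q})$ with constants independent of $\epsilon$ and $q$.*

*Proof.* By Lemma 2.1, $\rho=\bigoplus_{\epsilon,q}\ell^2_0(\Omega_{\epsilon,q})$ has no nonzero invariant vector. Every $L^2_0(Y^1_{\epsilon,q})$ embeds in the single representation $L^2_0(\mathcal Q_1)\oplus\pi_\rho$. Apply (S1), Proposition 3.3 and (S4). ∎

## 4. Charts and non-divergence

### 4.1. Charts of polynomial size

For $c\in H^1(S;\mathbb C)$ and a path $\gamma$ between points of $\Sigma$, put $c(\gamma)=\frac12c(\gamma-\iota\gamma)$. From now on, $\mathcal Q$ and its covers carry the continuous Finsler norm of [AGY]:

$$\|c\|_S=\sup_{\gamma\text{ saddle connection}}\frac{|c(\gamma)|}{|\omega(\gamma)|}.$$

By the definition, $g\in G$ is $\|g\|^2$-Lipschitz, and rotation and logarithmic scaling have unit speed. Write $\|f\|_{\rm Lip}$ for the supremum of $|f|$ plus its Lipschitz constant.

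There are finitely many combinatorial types $T$ of triangulations of the sphere with vertex set $\Sigma$, allowing loops and multiple edges. Lift each to the double cover branched over $\Sigma$, and fix a symplectic basis of integral cohomology there. A point $z=(x,y)\in\mathbb R^{2d}$, viewed as the class $x+iy$, assigns a complex number $z(\gamma)$ to every lifted edge.

Let $U_T$ be the open cone on which these numbers form positively oriented triangles, with total angle $2\pi$ over each pole and $6\pi$ over each zero. Gluing the triangles defines a map $\Phi_T:U_T\to\mathcal Q$, locally inverse to period coordinates. It need not be injective. We write $\Phi_{T*}w$ for the sum of a function $w$ over its fibres.

For $0<\eta\le1/2$, let $U_T(\eta)\subset U_T$ be the compact subset where $|z|\le1/\eta$ and all triangles have area at least $\eta$. The areas are quadratic forms in $z$, and the cone angles are locally constant. So the $\eta^C$-neighbourhood of $U_T(\eta)$ lies in $U_T(\eta/2)$.

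**Lemma 4.1.**

1. *On $U_T(\eta)$, the Finsler and Euclidean norms agree up to a factor $\eta^{-C}$. Each fibre of $\Phi_T$ has at most $\eta^{-C}$ points in $U_T(\eta)$.*
2. *There are functions $w_T:\mathbb R^{2d}\to[0,1]$, supported in $U_T(\eta^C)$ and with $\|w_T\|_{\rm Lip}\le\eta^{-C}$, such that $\chi_\eta=\sum_T\Phi_{T*}w_T$ is at most 1. Moreover $\chi_\eta(S)=1$ whenever $\operatorname{area}S\le2$ and $\operatorname{sys}S\ge\eta$.*

*Proof.* (1) Represent $c$ by the closed form that is constant on each triangle and has the prescribed edge integrals. Its size is $O(\eta^{-2}|c|)$, so $\|c\|_S\ll\eta^{-2}|c|$. Testing on the edges gives $|c|\ll\eta^{-1}\|c\|_S$.

If two points of $U_T(\eta)$ have the same image, they differ by an integral change of period coordinates. The norm comparison bounds that matrix by $O(\eta^{-3})$, which leaves at most $\eta^{-C}$ possibilities.

(2) Let $\operatorname{area}S\le2$ and $\operatorname{sys}S\ge\eta$. We use the Delaunay decomposition [MS]. The involution preserves it and fixes no open cell of positive dimension, so it can be refined to an invariant triangulation. Each triangle has circumradius $r$ equal to the distance from some point of $S$ to $\Sigma$.

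Along a shortest path from that point to $\Sigma$ there are $\lfloor r/\eta\rfloor$ disjoint discs of radius $\eta/2$ that avoid $\Sigma$. They are embedded, since otherwise some cylinder would have circumference less than $\eta$. Comparing areas gives $r\ll1/\eta$. Each triangle thus has sides in $[\eta,2r]$ and area at least $\eta^3/(4r)$. So $S\in\Phi_T(U_T(\eta_1))$ for some $T$, with $\eta_1=\eta^C$.

Choose $\psi_T:\mathbb R^{2d}\to[0,1]$ equal to 1 on $U_T(\eta_1)$, supported in $U_T(\eta_1/2)$, with Lipschitz constant at most $\eta^{-C}$. Put

$$\Psi=\sum_T\Phi_{T*}\psi_T,\qquad w_T=\frac{\psi_T}{\max(1,\Psi\circ\Phi_T)}.$$

Part (1) gives the Lipschitz bounds, and $\chi_\eta=\min(1,\Psi)$. ∎

The next lemma is the product structure used in [DGZZ1].

**Lemma 4.2.** *There are sets $A_{T,\mathcal D}\subset\mathbb Z^d$ with the following property. For an integer point $(x,y)\in U_T$, the surface $\Phi_T(x,y)$ lies in $\mathcal L_{\mathcal D}$ if and only if $y\in A_{T,\mathcal D}$. It has a single vertical band and vertical diagram $\mathcal D'$ if and only if $x\in A_{T,\mathcal D'}$.*

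*Proof.* If $(x,y)$ and $(x',y)$ lie in $U_T$, the trianglewise affine map between the two surfaces preserves the orientation, the labels and the horizontal measured foliation. Membership in $\mathcal L_{\mathcal D}$ depends only on these data. For the second statement, apply the rotation $(x,y)\mapsto(-y,x)$, which preserves $U_T$. ∎

### 4.2. Non-divergence at a fixed area

Minsky and Weiss [MW, Theorem 6.3] proved the following. Suppose $S$ has area one, and each saddle connection has length at least 1 on $u_sS$ for some $s\in[0,H]$. Then

$$\big|\{s\in[0,H]:\operatorname{sys}(u_sS)<\eta\}\big|\ll\eta^\kappa H.\tag{6}$$

If $S$ has no horizontal saddle connection shorter than 1, the hypothesis holds for all large $H$. So Birkhoff's theorem gives

$$\mu\{\operatorname{sys}<\eta\}\ll\eta^\kappa.\tag{7}$$

**Lemma 4.3.** *The number of $S\in\mathcal L_{\mathcal D}(N)$ with $\operatorname{sys}S<\eta\sqrt N$ is $O\big((\eta^\kappa+N^{-1/2})N^{d-1}\big)$.*

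*Proof.* By the parametrization preceding (2), only $O(N^{d-3/2})$ surfaces have a horizontal saddle connection shorter than $\sqrt N$. The others form a finite set permuted by $u_1$. Apply (6) to each of them, rescaled to area one, with a common large integer $H$.

If the rescaled surface $u_jS$ has systole less than $\eta$, then $u_sS$ has systole less than $2\eta$ for all $s\in[j,j+1]$. So this happens for a proportion $O(\eta^\kappa)$ of the integers $0\le j<H$. Now average over the finite invariant set. ∎

## 5. Equidistribution in residue classes

Fix $T$ and $\mathcal D$, and let $\epsilon=\epsilon_E$ be the class in Lemma 2.2.

**Proposition 5.1.** *Let $w$ be a Lipschitz function supported in $U_T(\eta)\cap\{1/2\le\langle x,y\rangle\le2\}$. For all $X\ge1$, $q\ge1$ and $v\in(\mathbb Z/q)^d$,*

$$X^{-2d}\sum_{x\in\mathbb Z^d}\ \sum_{\substack{y\in A_{T,\mathcal D}\\ y\equiv v\ (q)}}w\Big(\frac xX,\frac yX\Big)=\delta_{\mathcal D}\,\sigma_{\epsilon,q}(v)\int w+O\big((q/\eta)^C\|w\|_{\rm Lip}X^{-\kappa}\big).$$

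*Proof.* Write $\Omega=\Omega_{\epsilon,q}$ and $Y=Y_{\epsilon,q}$. If $v\notin\Omega$, the sum vanishes by Lemma 2.2, and so does the main term. Assume $v\in\Omega$.

Push $w$ forward by $z\mapsto(\Phi_T(z),v)$ to a function $f$ on $Y$. By Lemma 4.1,

$$K:=\|f\|_{\rm Lip}\le\eta^{-C}\|w\|_{\rm Lip}.$$

For $S\in\mathcal L_{\mathcal D}$ put $\tilde S=(S/X,\ y(S)\bmod q)\in Y$. The double sum in the statement is $\sum_{S\in\mathcal L_{\mathcal D}}f(\tilde S)$.

The shear $u_1$ permutes $\mathcal L_{\mathcal D}$ and fixes $y$, so it permutes the points $\tilde S$. We may therefore replace $f$ in this sum by

$$f_H=\frac1H\sum_{0\le j<H}f\circ u_j,$$

for any integer $H\ge2$. Note that $\|f_H\|_{\rm Lip}\ll H^2K$.

Let $\bar f(r)$ be the mean of $f$ over surfaces of area $r$. It is supported in $[1/2,2]$ and has Lipschitz norm $O(K)$. Integration over $Y$ gives $\int w=|\Omega|\Lambda\int\bar f(r)r^{d-1}dr$. Hence, by (2),

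$$X^{-2d}\sum_{S\in\mathcal L_{\mathcal D}}\bar f\Big(\frac{\operatorname{area}S}{X^2}\Big)=\frac{\delta_{\mathcal D}}{|\Omega|}\int w+O(KX^{-2}).$$

This is the main term. The remaining error is at most $X^{-2d}\sum_{S\in\mathcal L_{\mathcal D}}F(S/X)$, where

$$F(S)=\sum_{v'\in\Omega}\big|f_H(S,v')-\bar f(\operatorname{area}S)\big|.$$

Expanding the square and applying Corollary 3.4 shows that $f_H-\bar f(r)$ has $L^2$ norm $O(KH^{-\kappa})$ on each area level. Thus

$$\int_{\mathcal Q}F\,d\mathrm{vol}\ll q^dKH^{-\kappa}.$$

Let $\chi=\chi_{1/H}$ be given by Lemma 4.1, with associated functions $w_{T'}$. Since $F\ll q^dK$, Lemma 4.3 bounds the contribution of $(1-\chi)F$ by $O(q^dK(H^{-\kappa}+X^{-1}))$.

For the nonnegative function $\chi F$, enlarge the sum to all integer points. It becomes a sum of Riemann sums, of mesh $1/X$, for the functions $w_{T'}\cdot(F\circ\Phi_{T'})$ on $\mathbb R^{2d}$. These functions have Lipschitz norm $O(q^dKH^C)$ and are supported in a ball of radius $H^C$. So this contribution is at most

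$$\int F\,d\mathrm{vol}+O(q^dKH^CX^{-1}).$$

The total error is $O(q^dK(H^{-\kappa}+H^CX^{-1}))$. Take $H$ of the order of a small power of $X$. ∎

Call a cube $I\times J\subset\mathbb R^d\times\mathbb R^d$ of side $h$ *good* if its $h$-neighbourhood lies in $U_T(h)\cap\{1/2\le\langle x,y\rangle\le2\}$.

**Corollary 5.2.** *If $I\times J$ is good, then for every box $J'\subset J$ and all $X,q,v$,*

$$X^{-d}\,\#\{y\in A_{T,\mathcal D}\cap XJ':y\equiv v\ (q)\}=\delta_{\mathcal D}\,\sigma_{\epsilon,q}(v)\,|J'|+O\big((q/h)^CX^{-\kappa}\big).$$

*The same holds for boxes contained in $I$.*

*Proof.* We may assume that $X$ exceeds a large power of $1/h$, since otherwise the claim is trivial. Approximate the indicator of $I\times J'$ from above and below by Lipschitz functions with transition width $hX^{-\kappa/2}$, and apply Proposition 5.1. Then divide by $\#(XI\cap\mathbb Z^d)=(hX)^d(1+O(1/(hX)))$. For the last statement, use the good cube $(-J)\times I$. ∎

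## 6. The circle method for a product set

Let $c_q(k)=\sum_{r\in(\mathbb Z/q)^\times}e(rk/q)$ be Ramanujan's sum. Write $(q,N)$ for the greatest common divisor and $\tau(N)$ for the number of divisors. Put $X=\sqrt N$.

**Lemma 6.1.** *The matrix $\big(c_q(\langle u,v\rangle-N)\big)$, indexed by $u,v\in(\mathbb Z/q)^d$, has operator norm at most $q^{(d+1)/2}(q,N)^{1/2}$.*

*Proof.* The matrix is the product of the Fourier matrix, of norm $q^{d/2}$, and the operator $\sum_re(-rN/q)D_r$. Here $D_r$ is dilation by $r$. The $D_r$ form a unitary representation of the abelian group $(\mathbb Z/q)^\times$. So the norm of the second factor is at most the largest modulus of a Gauss sum $g(\psi,N)=\sum_r\psi(r)e(-rN/q)$, over characters $\psi$ of this group.

The modulus $|g(\psi,k)|$ is constant on the orbit of $N$ under multiplication by units. This orbit has $\varphi(q/(q,N))$ elements. By Parseval, $\sum_{k\bmod q}|g(\psi,k)|^2=q\varphi(q)$. Therefore

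$$|g(\psi,N)|^2\le\frac{q\,\varphi(q)}{\varphi(q/(q,N))}\le q\,(q,N).\qquad∎$$

**Lemma 6.2.** *Let $A',A\subset\mathbb Z^d$ be arbitrary sets, each contained in a cube of side $X$. For $q\le X$ and $t\in\mathbb R$, the sum*

$$W(q,t)=\sum_{x\in A'}\sum_{y\in A}c_q(\langle x,y\rangle-N)\,e(t\langle x,y\rangle)$$

*satisfies*

$$|W(q,t)|\ll X^{2d}\,(q,N)^{1/2}\,q^{(1-d)/2}\,\frac{(1+qX|t|)^C}{(1+X^2|t|)^{d/2}}.$$

*Proof.* After a signed permutation of the coordinates of $y$, the form is the dot product. Put $Z=\lceil2X/q\rceil$. Write $x=x_0+u+qa$ and $y=y_0+v+qb$, with fixed integer vectors $x_0,y_0$, and with $u,v\in[0,q)^d$ and $a,b\in[0,Z)^d$. Up to unimodular factors depending on $x$ alone or on $y$ alone,

$$e(t\,x\cdot y)=e(tq^2\,a\cdot b)\;e\big(t(u\cdot v+q\,u\cdot b+q\,a\cdot v)\big).$$

The last factor is a smooth function of the bounded variables $u/q,\ v/q,\ qa/X,\ qb/X$. Its derivatives of order $j$ are $O_j((1+qX|t|)^j)$. Multiply it by a fixed smooth cutoff and expand in a Fourier series. This writes it as a combination of products of a unimodular function of $x$ and a unimodular function of $y$. The coefficients have total modulus $O((1+qX|t|)^C)$.

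The remaining kernel is the tensor product of the matrix in Lemma 6.1 with $d$ copies of the matrix $(e(\beta ab))_{0\le a,b<Z}$, where $\beta=tq^2$. The squared norm of the latter is trivially at most $Z^2$.

If $\beta\ne0$, split the range of $a$ into $O(1+|\beta|Z)$ intervals of length at most $1/(2|\beta|)$. On each interval the points $\beta a$ are $|\beta|$-separated modulo 1. The large sieve bounds the squared norm of each block by $Z+1/|\beta|$. So the squared norm of the whole matrix is

$$\ll\min\Big(Z^2,\frac{(1+|\beta|Z)^2}{|\beta|}\Big)\ll\frac{X^2}{q^2}\cdot\frac{(1+qX|t|)^2}{1+X^2|t|}.$$

Multiply these norms together and use $|A|^{1/2}|A'|^{1/2}\ll X^d$. ∎

**Proposition 6.3.** *Fix $\delta,\delta',C_0,\kappa_0>0$ and nonzero classes $\epsilon,\epsilon'$ modulo 2. Let $L\ge1$, and let $I,J\subset[-L,L]^d$ be cubes of side at most 1. Let $A'\subset\mathbb Z^d\cap XI$ and $A\subset\mathbb Z^d\cap XJ$. Suppose that for every box $J'\subset J$ and all $q,v$,*

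$$\Big|X^{-d}\,\#\{y\in A\cap XJ':y\equiv v\ (q)\}-\delta\,\sigma_{\epsilon,q}(v)|J'|\Big|\le Lq^{C_0}X^{-\kappa_0},$$

*and that the same holds for $A',I,\delta',\epsilon'$. Then*

$$\#\{(x,y)\in A'\times A:\langle x,y\rangle=N\}=X^{2d-2}\Big(\delta\delta'\,\mathfrak s(N)\,\lambda(I\times J)+O(L^CX^{-\kappa})\Big),$$

*where $\mathfrak s(N)=\big(1+(-1)^{N+\langle\epsilon',\epsilon\rangle}\big)\Pi_n(N)$. The constants depend only on $d$ and the fixed data.*

*Proof.* We use the delta method of Duke–Friedlander–Iwaniec and Heath-Brown, in the form of [MV, Proposition 1.2]. For $Q\ge1$, $\theta>0$, $B>0$ and $k\in\mathbb Z$,

$$1_{k=0}=\sum_{q\le Q}c_q(k)\int_{|t|<(qQ)^{-1+\theta}}p_q(t)\,e(tk)\,dt+O_{B,\theta}(Q^{-B}).$$

Here $p_q(t)\ll1$, and $p_q(t)=1+O(q/Q)$ when $|t|\le Q^{-2}$.

Let $\theta>0$ be small, and put $R=X^\theta$ and $Q=X/\sqrt R$. The required count is

$$\sum_{q\le Q}\int_{|t|<(qQ)^{-1+\theta}}p_q(t)\,e(-tN)\,W(q,t)\,dt+O(1).$$

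Throughout this range $qX|t|\le R^3$. Sorting $q$ by the value of $(q,N)$ gives

$$\sum_{q\le X}\frac{(q,N)^{1/2}}{q^{1/2}}\ll\tau(N)X^{1/2},\qquad\sum_{q\ge R'}\frac{(q,N)^{1/2}}{q^{3/2}}\ll\frac{\tau(N)}{\sqrt{R'}}\quad(R'\ge1).\tag{8}$$

*Minor arcs.* If $|t|>1/(qX)$, Lemma 6.2 and $d\ge4$ give

$$|W(q,t)|\ll X^{2d-2}R^Cq^{1/2}(q,N)^{1/2}.$$

The range of $t$ has length $O(R^3/(qX))$. By (8), this part contributes $O(X^{2d-2}\,\tau(N)R^CX^{-1/2})$.

If $|t|\le1/(qX)$, put $s=X^2t$. Lemma 6.2 gives

$$X^{-2d}|W(q,t)|\ll(q,N)^{1/2}q^{-3/2}(1+|s|)^{-2}.\tag{9}$$

By (8), the part where $q>R$ or $|s|>R$ contributes $O(X^{2d-2}\,\tau(N)R^{-1/2})$.

*Major arcs.* There remains the range $q\le R$, $|s|\le R$. Here $|t|\le Q^{-2}$, so $p_q(t)=1+O(R/Q)$. Split $x$ and $y$ into residue classes modulo $q$, and apply partial summation in each coordinate. The hypothesis gives

$$X^{-2d}\,W(q,t)=\delta\delta'\,G_q\,\mathcal I(s)+O\big((RL)^CX^{-\kappa_0}\big),$$

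where

$$G_q=\sum_{u,v}\sigma_{\epsilon',q}(u)\,\sigma_{\epsilon,q}(v)\,c_q(\langle u,v\rangle-N),\qquad\mathcal I(s)=\int_{I\times J}e(s\langle x,y\rangle)\,dx\,dy.$$

Both probabilities have $\ell^2$ norm $O(q^{-d/2})$. So Lemma 6.1 gives $G_q\ll(q,N)^{1/2}q^{(1-d)/2}$. Plancherel's theorem gives $|\mathcal I(s)|\le\min(1,|s|^{-d/2})$. Thus $G_q\mathcal I(s)$ obeys the bound in (9), and we may complete the sum and the integral. The count divided by $X^{2d-2}$ is

$$\delta\delta'\sum_{q\ge1}G_q\int_{\mathbb R}\mathcal I(s)e(-s)\,ds+O\Big(\tau(N)R^{-1/2}+\tau(N)R^CX^{-1/2}+(RL)^CX^{-\kappa_0}\Big).$$

The exponent $C$ is independent of $\theta$, and $\tau(N)=X^{o(1)}$. For small $\theta$ the error is therefore $O(L^CX^{-\kappa})$.

*The singular integral.* Push Lebesgue measure on $I\times J$ forward by $\langle x,y\rangle$. Its density at $r>0$ is $r^{d-1}\lambda(r^{-1/2}(I\times J))$. This is continuous, because hyperplanes are $\lambda$-null. By Fourier inversion the integral above equals $\lambda(I\times J)$.

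*The singular series.* Since $\sum_{q\mid m}c_q(k)=m\,1_{m\mid k}$, we have

$$\sum_{q\mid m}G_q=m\cdot\mathbb P\big(\langle u,v\rangle\equiv N\bmod m\big),$$

where $u,v$ are independent with laws $\sigma_{\epsilon',m}$ and $\sigma_{\epsilon,m}$. The right side is multiplicative in $m$.

Let $m=\ell^j$ with $\ell$ prime and $j\ge1$. The vector $u$ is primitive, and $v$ is uniform given its class modulo $\ell$. So $\langle u,v\rangle$ is uniform given its class modulo $\ell$, and the value is the same as for $j=1$. That value is $1+(-1)^{N+\langle\epsilon',\epsilon\rangle}$ for $\ell=2$. For odd $\ell$ it is

$$\ell\cdot\frac{\ell^{d-1}-1_{\ell\mid N}}{\ell^d-1}=\frac{1-1_{\ell\mid N}\,\ell^{1-d}}{1-\ell^{-d}}.$$

Letting $m$ run through the factorials gives $\sum_qG_q=\mathfrak s(N)$. ∎

## 7. Proof of Theorem 3

Let $\mathcal N$ be the number to be estimated, and put $X=\sqrt N$. Take $w_T$ and $\chi_\eta$ from Lemma 4.1. By Lemmas 4.2 and 4.3,

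$$\mathcal N=\sum_T\ \sum_{\substack{x\in A_{T,\mathcal D'},\ y\in A_{T,\mathcal D}\\ \langle x,y\rangle=N}}w_T\Big(\frac xX,\frac yX\Big)+O\big((\eta^\kappa+X^{-1})X^{2d-2}\big).$$

Partition $\mathbb R^{2d}$ into half-open cubes $I\times J$ of side $h$. For each $T$, keep those that meet $\operatorname{supp}w_T\cap\{\langle x,y\rangle=1\}$. If $h\le\eta^{C_1}$ for a large enough constant $C_1$, all these cubes are good, and there are at most $h^{-C}$ of them. They lie in a ball of radius $\eta^{-C}$. By the definition of $\lambda$, their total $\lambda$-measure is $O(\eta^{-C})$.

Corollary 5.2 verifies the hypotheses of Proposition 6.3 on each cube, with $L=h^{-C}$. So the number of pairs $(x,y)$ in the sum that lie in $XI\times XJ$ is

$$X^{2d-2}\big(\delta_{\mathcal D}\delta_{\mathcal D'}\,\mathfrak s(N)\,\lambda(I\times J)+O(h^{-C}X^{-\kappa})\big).$$

By (F3), $\mathfrak s(N)=(1+(-1)^{N+|E\cap E'|})\Pi_n(N)$, which is bounded.

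On each cube $w_T$ varies by $O(\eta^{-C}h)$. Summing over the cubes and over $T$ gives

$$\frac{\mathcal N}{X^{2d-2}}=\delta_{\mathcal D}\delta_{\mathcal D'}\,\mathfrak s(N)\int_{\mathcal Q_1}\chi_\eta\,d\lambda+O\big(\eta^\kappa+\eta^{-C}h+h^{-C}X^{-\kappa}\big).$$

By (7), the integral is $\Lambda+O(\eta^\kappa)$. Choose $h=X^{-a}$ and $\eta=h^b$, with $a,b>0$ small. All the errors are then $O(X^{-\kappa})$ for a new $\kappa>0$. Finally, $\delta_{\mathcal D}\delta_{\mathcal D'}\Lambda=c_{\mathcal D}c_{\mathcal D'}/\Lambda$. This proves Theorem 3, and with it Theorems 1 and 2. ∎
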